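\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Fourth moments and maps between ball quotients]{Oscillator representations, fourth moments, and maps between ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for large $n$, a compact congruence quotient of the complex $n$-ball has no non-constant holomorphic map to a compact ball quotient of smaller dimension. This answers a question of Siu for these manifolds. The result comes from an estimate valid for every cocompact lattice in $PU(n,1)$: the mean energy of an equivariant holomorphic map to a ball of smaller dimension decays faster than any power of $n$. We deduce this estimate from an approximate Wick formula for the fourth moments of holomorphic one-forms with unitary coefficients, which we prove using the dual pair $(U(n,1),U(2))$.
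\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns a question of Siu \cite{Siu}: can a compact quotient of the complex $n$-ball map holomorphically onto a compact ball quotient of smaller dimension? We will show that the answer is no when the source is a congruence quotient and $n$ is large, with no condition on the target. For an arbitrary source, we will show that such a map forces a very small Laplace eigenvalue. Both results rest on the fact that holomorphic one-forms on ball quotients of large dimension have almost Gaussian fourth moments. We begin with this statement.

\subsection{Fourth moments of holomorphic one-forms}
Let $\B^n$ be the unit ball in $\C^n$, let $\Gamma\subset PU(n,1)$ be a torsion-free cocompact lattice, and let $X=\Gamma\backslash\B^n$. We call $X$ a compact ball quotient. Integrals over $X$, and the norms $\|\cdot\|$ in $L^2$, refer to the invariant measure of total mass one.

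Let $\Hs$ be a separable Hilbert space with a unitary action of $\Gamma$, and let $\eta$ be a closed, $\Gamma$-equivariant, $\Hs$-valued holomorphic one-form on $\B^n$. Writing $\eta_1,\ldots,\eta_n\in\Hs$ for its components in a unitary frame, set
\begin{equation}\label{eq:eS}
e=\sum_i|\eta_i|^2,\qquad S=\sum_i\eta_i\otimes\overline{\eta_i}.
\end{equation}
Thus $e$ is a function on $X$ and $S$ is a section of the flat bundle with fiber $\Hs\otimes\overline{\Hs}$. The Laplacian $\Delta\geq0$ acts on both.

\begin{theorem}\label{thm:wick}
For every integer $A\geq1$ there is $n_0(A)$ with the following property. Let $n\geq n_0(A)$, and let $e_0$, $S_0$ be the projections of $e$, $S$ to the spectral interval $[0,n^{-A}]$ of $\Delta$. Then
\begin{align}
\Big|\,\|e\|^2-\|e_0\|^2-\tfrac1n\|S_0\|^2\Big|&\leq n^{-A}\|e\|^2,\label{eq:wick1}\\
\Big|\,\|S\|^2-\|S_0\|^2-\tfrac1n\|e_0\|^2\Big|&\leq n^{-A}\|e\|^2.\label{eq:wick2}
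\end{align}
\end{theorem}

The number $n_0(A)$ does not depend on $\Gamma$, $\Hs$ or $\eta$. If the $\eta_i$ were independent copies of a centered complex Gaussian vector, and $e_0$, $S_0$ were the means of $e$, $S$, then both left hand sides would vanish by Wick's formula.

\subsection{Maps to balls of smaller dimension}
Let $\rho:\Gamma\to PU(m,1)$ be a homomorphism and $f:\B^n\to\B^m$ a $\rho$-equivariant holomorphic map. We normalize the energy density $|df|^2$ so that it equals $n$ for the identity of $\B^n$. Its mean is proportional to the Toledo invariant of $\rho$, and the Schwarz lemma bounds it by $\min(m,n)$. For $m\geq n$ this is the sharp Milnor--Wood inequality (see \cite{Corlette}). For $m<n$ it is far from sharp.

\begin{theorem}\label{thm:energy}
For every $A\geq1$ there is $n_1(A)$ such that, if $n\geq n_1(A)$ and $m<n$, then
\[
\int_X|df|^2\leq n^{-A}
\]
for all $\Gamma$, $\rho$ and $f$ as above.
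\end{theorem}

Here $\Gamma$ need not be arithmetic, and $\rho$ need not have discrete image. Write $\lambda_1(X)$ for the first non-zero eigenvalue of $\Delta$ on functions.

\begin{theorem}\label{thm:siu}
For every $A\geq1$ there is $n_2(A)$ with the following property. Let $X$ be a compact ball quotient of dimension $n\geq n_2(A)$, and let $X'\to X$ be a connected unramified cover of degree $d$.
\begin{enumerate}
\item[(a)] If $X'$ has a non-constant holomorphic map to a compact ball quotient of dimension less than $n$, then $\lambda_1(X)\leq d\,n^{-A}$.
\item[(b)] If $X$ is a congruence arithmetic quotient and $d\leq n^A$, then $X'$ has no such map. In particular, $X$ has none.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:groups}
Let $\Gamma\subset PU(n,1)$ be a torsion-free cocompact congruence lattice, with $n\geq n_2(1)$. Every homomorphism from $\Gamma$ to a torsion-free cocompact lattice in $PU(m,1)$, $m<n$, has cyclic image.
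\end{corollary}

We have not computed the thresholds $n_i(A)$. We also do not settle Siu's question for arbitrary lattices, since non-congruence covers of large degree can have arbitrarily small $\lambda_1$.

\subsection{Relation with earlier work}
In low dimension there are maps onto curves of genus at least two. Livn\'e \cite{Livne} found examples with $n=2$, and Deraux \cite{Deraux} found one with $n=3$. In the other direction, Koziarz and Mok \cite{KM} proved that a surjection between compact ball quotients of different dimensions is never a submersion. Klingler \cite{Klingler} obtained rigidity theorems for low-dimensional representations of congruence lattices attached to division algebras of prime degree. Theorem~\ref{thm:siu} allows arbitrary singular fibers and all types of arithmetic lattices.

We obtain identities between spectral measures by expanding an integral of four automorphic functions in different ways. This method was used on hyperbolic surfaces by Bernstein and Reznikov \cite{BR} and, under the name of conformal bootstrap, by Bonifacio \cite{Bonifacio} and by Kravchuk, Maz\'a\v{c} and Pal \cite{KMP}. Test functions with prescribed double zeros are familiar from \cite{CE,Mazac}. Our contribution is an analysis of these identities for $PU(n,1)$ as $n\to\infty$. The last step compares the degree of a linear system with a spectral gap, as in Abramovich's bound for the gonality of modular curves \cite{Abramovich}.

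\subsection{Notation}
\begin{itemize}
\item $\kappa=-i\partial\overline\partial\log(1-|z|^2)$ : the K\"ahler form of a ball. Thus $|df|^2=\tr_\kappa f^*\kappa$.
\item $\Delta$ : the invariant operator equal to $-\sum_i\partial_i\overline\partial_i$ at the origin.
\item $|d\sigma|^2$ : the invariant norm equal to $\frac12\sum_i(|\partial_i\sigma|^2+|\overline\partial_i\sigma|^2)$ at the origin. On a flat unitary bundle, $\Delta$ is the self-adjoint operator attached to the form $\int_X|d\sigma|^2$.
\item $P^\vee(x)=P(1-x)$, for a polynomial $P$.
\item Implied constants never depend on $n$, $\Gamma$, $\Hs$ or $\eta$. We always assume $n\geq2$.
\end{itemize}

\section{Holomorphic one-forms and the oscillator representation}

We first arrange the derivatives of $\eta$ into a submodule of the Fock model (\S\ref{ss:J}) and compute the action of $\Delta$ on their norms (\S\ref{ss:laplace}). The tensor square of this module (\S\ref{ss:square}) then gives an exact relation between the spectral measures of $e$ and $S$ (\S\ref{ss:sumrule}).

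\subsection{The module $J$}\label{ss:J}
Let $G=PU(n,1)$, and let $K=U(n)$ be the stabilizer of $0\in\B^n$. For $a\in\C^n$, the holomorphic vector field $(a-\langle z,a\rangle z)\cdot\partial/\partial z$ generates a one-parameter subgroup of $G$. Write the corresponding left-invariant vector field on $G$ as $\sum_i(a_iZ_i+\overline{a_i}\,\overline Z_i)$. The $Z_i$ and $\overline Z_i$ generate the complexified Lie algebra $\mathfrak g$, and on right $K$-invariant functions
\begin{equation}\label{eq:casimir}
\Delta=-\tfrac12\sum_i(Z_i\overline Z_i+\overline Z_iZ_i).
\end{equation}

Give $\C[\zeta_1,\ldots,\zeta_n,w]$ the Fock inner product: $1$ has norm one, and multiplication by a variable is adjoint to differentiation in that variable. For $k\geq1$ let
\[
J_k=\{p(\zeta)w^{k-1}: p\text{ homogeneous of degree }k\},\qquad d_k=\dim J_k=\binom{n+k-1}{k},
\]
and let $J=\bigoplus_{k\geq1}J_k$. The oscillator representation of $\mathfrak g$ on $J$ is given by
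\begin{equation}\label{eq:fock}
Z_i=\zeta_iw,\qquad \overline Z_i=-\frac{\partial^2}{\partial\zeta_i\,\partial w}=-Z_i^*.
\end{equation}
Write $\eta=dh$ with $h:\B^n\to\Hs$ holomorphic. Define $\Phi:J\to C^\infty(G,\Hs)$ by
\[
\Phi(p\,w^{k-1})(g)=\big(p(\partial/\partial z)(h\circ g)\big)(0).
\]

\begin{lemma}\label{lem:Phi}
We have $\Phi(v)(\gamma g)=\gamma\,\Phi(v)(g)$ for $\gamma\in\Gamma$. The map $\Phi$ commutes with $Z_i$ and $\overline Z_i$, and right translations by $K$ correspond to unitary substitutions in $\zeta$.
\end{lemma}

\begin{proof}
The first claim holds because $h\circ\gamma-\gamma h$ is constant, and the last is the chain rule. Differentiating $h\circ g$ in $g$ along $Z_i$ applies the operator $\partial/\partial z_i$. Differentiating along $\overline Z_i$ applies $-z_i\sum_jz_j\partial/\partial z_j$. On a functional $p(\partial/\partial z)|_{z=0}$ of degree $k$, these operators act by $p\mapsto\zeta_ip$ and $p\mapsto-(k-1)\partial p/\partial\zeta_i$. This agrees with \eqref{eq:fock}.
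\end{proof}

\subsection{Action of the Laplacian}\label{ss:laplace}
Letting $v$ run over an orthonormal basis of $J_k$, define
\[
e_k=\frac n{d_k}\sum_v|\Phi(v)|^2,\qquad S_k=\frac n{d_k}\sum_v\Phi(v)\otimes\overline{\Phi(v)},\qquad k\geq1.
\]
These descend to $X$ by Lemma~\ref{lem:Phi}, and $e_1=e$, $S_1=S$. Define polynomials $q_k(\xi)$ of degree $k-1$ by $q_1=1$ and
\begin{equation}\label{eq:rec}
-n\xi\,q_k=k(n+k)(q_{k+1}-q_k)-k(k-1)(q_k-q_{k-1}),\qquad k\geq1.
\end{equation}

\begin{lemma}\label{lem:rec}
We have $e_k=q_k(\Delta/n)e$ and $S_k=q_k(\Delta/n)S$.
\end{lemma}

\begin{proof}
Regard elements of $J\otimes\overline J$ as operators of finite rank on $J$, so that $\mathfrak g$ acts by commutators. Then $S_k$ is the image of $n\Pi_k/d_k$ under $\Phi\otimes\overline\Phi$, where $\Pi_k$ is the projector onto $J_k$. By \eqref{eq:casimir}, the operator $-\Delta$ corresponds to
\[
\Pi\longmapsto\sum_i(Z_i\Pi Z_i^*+Z_i^*\Pi Z_i)-\tfrac12(D\Pi+\Pi D),\qquad D=\sum_i(Z_iZ_i^*+Z_i^*Z_i).
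\]
On $J_k$ we have $\sum_iZ_iZ_i^*=k(k-1)$ and $\sum_iZ_i^*Z_i=k(n+k)$. Hence $\Pi_k$ is sent to
\[
k(k+1)\Pi_{k+1}+(k-1)(n+k-1)\Pi_{k-1}-k(n+2k-1)\Pi_k.
\]
Since $(k+1)d_{k+1}=(n+k)d_k$, this gives
\[
-\Delta S_k=k(n+k)(S_{k+1}-S_k)-k(k-1)(S_k-S_{k-1}).
\]
The same computation applies to $e_k$, and the lemma follows by induction.
\end{proof}

\subsection{The tensor square of $J$}\label{ss:square}
For $k\geq1$, put
\begin{equation}\label{eq:psi}
\psi_k(x)=\frac{(n+k)x^k-kx^{k-1}}n.
\end{equation}

\begin{proposition}\label{prop:F}
There is a linear form $F:\R[x]\to\R$ such that, for all $k\geq1$,
\[
\int_Xe_k\,e=F(\psi_k),\qquad\int_X\langle S_k,S\rangle=-F(\psi_k^\vee).
\]
\end{proposition}

\begin{proof}
View $J\otimes J$ inside $\mathcal P=\C[\zeta,w,\zeta',w']$. The group $U(2)$ acts on each pair $(\zeta_i,\zeta_i')$ by the standard representation and on $(w,w')$ by its dual. This action commutes with $\mathfrak g$, and $J\otimes J$ is the weight space of weight $(1,1)$. By Kashiwara and Vergne \cite{KV}, we have $\mathcal P=\bigoplus_\tau V_\tau\otimes\tau$, where the $\tau$ are distinct irreducible representations of $U(2)$ and the $V_\tau$ are distinct irreducible $\mathfrak u(n,1)$-modules. The $\tau$ containing the weight $(1,1)$ have highest weight $(1+l,1-l)$ with $l\geq0$, and they contain it once. They have a common central character, so the corresponding $V_\tau$ remain distinct over $\mathfrak g$. Thus
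\[
J\otimes J=\bigoplus_{l\geq0}V_l
\]
is a multiplicity-free sum of irreducible $\mathfrak g$-modules.

For $0\leq x\leq1$ let $c=\sqrt x$ and $s=\sqrt{1-x}$. Consider the rotation $\zeta\mapsto c\zeta+s\zeta'$, $\zeta'\mapsto-s\zeta+c\zeta'$, which acts in the same way on $(w,w')$. Let $R(x)$ be this rotation followed by orthogonal projection to $J\otimes J$. On $V_l$ it acts by a zonal matrix coefficient of $SU(2)$, namely $L_l(2x-1)$, where $L_l$ is the Legendre polynomial. The flip $\iota$ of $J\otimes J$ is the rotation with $x=0$ composed with a diagonal matrix of determinant $-1$. It therefore acts on $V_l$ by $-(-1)^l$, and so
\begin{equation}\label{eq:flip}
\iota R(x)=-R(1-x).
\end{equation}
The component of $R(x)(p(\zeta)w^{k-1}\zeta_i')$ in $J_k\otimes J_1$ is
\[
c^{k-1}w^{k-1}\Big(c^{k+1}p\,\zeta_i'-s^2c^{k-1}\zeta_i\sum_j\frac{\partial p}{\partial\zeta_j}\zeta_j'\Big).
\]
Using Euler's identity, we find that
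\begin{equation}\label{eq:trace}
\tr\big((\Pi_k\otimes\Pi_1)R(x)\big)=d_kx^{k-1}\big(nx-k(1-x)\big)=nd_k\,\psi_k(x).
\end{equation}

Now define a hermitian form on $J\otimes J$ by
\[
B(v\otimes v',u\otimes u')=\int_{\Gamma\backslash G}\langle\Phi(v),\Phi(u)\rangle\,\langle\Phi(v'),\Phi(u')\rangle,
\]
using the invariant probability measure. By Lemma~\ref{lem:Phi} it is invariant under $\mathfrak g$ and $K$, as is the Fock inner product. The pieces of $J\otimes J$ of fixed degree are finite-dimensional and orthogonal for both forms. Hence $B=\langle b\,\cdot,\cdot\rangle$ for an operator $b$ commuting with $\mathfrak g$, and $b$ acts on each $V_l$ by a real scalar $b_l$. Define $F$ by $F(L_l(2x-1))=n^2b_l$. Applying $F$ to the matrix entries of $R(x)$ gives $n^2b$. Since
\[
\int_Xe_k\,e=\frac n{d_k}\tr\big((\Pi_k\otimes\Pi_1)b\big),\qquad
\int_X\langle S_k,S\rangle=\frac n{d_k}\tr\big((\Pi_k\otimes\Pi_1)\iota b\big),
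\]
the result follows from \eqref{eq:flip} and \eqref{eq:trace}.
\end{proof}

\subsection{A relation between spectral measures}\label{ss:sumrule}
Let $\mu$ and $\nu$ be the spectral measures of $e$ and $S$ for the operator $\Delta/n$. They are positive measures on $[0,\infty)$, and all their moments are finite because $e$ and $S$ are smooth. Their masses are $\|e\|^2$ and $\|S\|^2$. Note that $|S|\leq e$ pointwise.

The polynomials $1,\psi_1,\psi_2,\ldots$ form a basis of $\R[x]$. Define linear maps $T:\R[x]\to\R[\xi]$ and $\beta:\R[x]\to\R$ by
\[
T1=0,\quad T\psi_k=q_k,\qquad\beta(1)=1,\quad\beta(\psi_k)=0.
\]

\begin{proposition}\label{prop:sumrule}
For every $P\in\R[x]$,
\begin{equation}\label{eq:sumrule}
\int TP\,d\mu+\int T(P^\vee)\,d\nu=\frac n{n-1}\big(\beta(P^\vee)-\beta(P)\big)\big(\|e\|^2-\|S\|^2\big).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rec} and Proposition~\ref{prop:F}, the identities
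\[
F(P)=\int TP\,d\mu+\beta(P)F(1),\qquad -F(P^\vee)=\int TP\,d\nu-\beta(P)F(1)
\]
hold on the basis above, and hence for all $P$. Apply the second to $P^\vee$ and add it to the first. It remains to compute $F(1)$. Since $\psi_1+\psi_1^\vee=(n-1)/n$, we have $\|e\|^2-\|S\|^2=\frac{n-1}nF(1)$.
\end{proof}

\section{The spectral measures in large dimension}

After describing $T$ for large $n$ (\S\ref{ss:T}), we show that \eqref{eq:sumrule} confines $\mu$ and $\nu$ to small neighborhoods of the points
\[
\xi_j=\frac{j(n-j)}n,\qquad j=0,1,2,\ldots
\]
(\S\ref{ss:conc}). Theorem~\ref{thm:wick} follows in \S\ref{ss:wick}. We may assume $\eta\neq0$, and we scale it so that $\|e\|=1$. Throughout this section $N\geq1$ is a fixed integer, $n$ is large in terms of $N$, and constants may depend on $N$. A polynomial depending on $n$ is called \emph{bounded} if its degree and its coefficients are $O(1)$.

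\subsection{Behaviour of $T$ for large $n$}\label{ss:T}
Let $W_N$ be the space of $P\in\R[x]$ of degree at most $4N-2$ that are divisible by $x^N$ and satisfy $P^\vee=P$.

\begin{lemma}\label{lem:T}
\begin{enumerate}
\item[(a)] For $k\geq1$, the polynomial $Tx^k$ has degree $k-1$. As $n\to\infty$ it converges to $T_\infty x^k:=\prod_{i=1}^{k-1}(1-\xi/i)$.
\item[(b)] The linear map $T_\infty$, with $T_\infty1=0$, sends $W_N$ isomorphically onto the space of odd polynomials of degree at most $4N-3$ vanishing at $1,\ldots,N-1$.
\item[(c)] For every $P$ we have $TP(0)=P(1)-\beta(P)$.
\item[(d)] If $P$ is bounded and divisible by $x^N$, then $\beta(P)=O(n^{-N})$, and $TP(\xi_j)=O(n^{j-N})$ for $1\leq j<N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:psi},
\begin{equation}\label{eq:Trec}
(n+k)Tx^k=nq_k+k\,Tx^{k-1},\qquad(n+k)\beta(x^k)=k\,\beta(x^{k-1}).
\end{equation}
After division by $n$, the recursion \eqref{eq:rec} tends to $q_{k+1}=(1-\xi/k)q_k$. This proves (a).

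For (b), write $T_\infty x^i=(-1)^{i-1}\binom{\xi-1}{i-1}$. Vandermonde's identity gives
\[
T_\infty(1-x)^k=-\sum_{i=1}^k\binom ki\binom{\xi-1}{i-1}=-\binom{\xi+k-1}{k-1}=-(T_\infty x^k)(-\xi).
\]
Thus $T_\infty(P^\vee)(\xi)=-T_\infty P(-\xi)$ for all $P$. The map $T_\infty:x\R[x]\to\R[\xi]$ is bijective and lowers degrees by one. So $T_\infty P$ is odd exactly when $P^\vee-P$ is constant, and evaluation at $1/2$ shows that this constant must be zero. Moreover, for an integer $j\geq1$, the value $T_\infty x^k(j)$ vanishes if and only if $k>j$. Hence $P\in x\R[x]$ is divisible by $x^N$ exactly when $T_\infty P$ vanishes at $1,\ldots,N-1$. This proves (b).

Part (c) holds for $P=1$, and it holds for $P=\psi_k$ because $q_k(0)=1=\psi_k(1)$.

The bound for $\beta$ in (d) follows from \eqref{eq:Trec}. For the other bound, fix $j\geq1$ and let
\[
\phi(t)=\sum_{k\geq0}\phi_kt^k=(1-t)^j\sum_{l\geq0}\frac{(j)_l^2}{l!\,(n)_l}\,t^l,
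\]
where $(a)_l$ is the rising factorial. The hypergeometric equation for the last sum is equivalent to
\[
(1-t)\big(t(1-t)\phi''+(n-t)\phi'\big)=-n\xi_j\,\phi.
\]
Comparing coefficients shows that $\phi_1=-\xi_j$ and that the sequence $k\phi_k$ satisfies \eqref{eq:rec} at $\xi=\xi_j$. Therefore $q_k(\xi_j)=-k\phi_k/\xi_j$. Only terms with $l\geq k-j$ contribute to $\phi_k$, so $q_k(\xi_j)=O(n^{j-k})$ for fixed $k\geq j$. By (a) we have $Tx^j(\xi_j)=O(1)$. Induction with \eqref{eq:Trec} now gives $Tx^k(\xi_j)=O(n^{j-k})$ for fixed $k\geq j$, which implies (d).
\end{proof}

\subsection{Concentration near the points $\xi_j$}\label{ss:conc}
Put $\sigma=\mu+\nu$, a measure of mass at most $2$. Define
\[
r_N(\xi)=\xi\,(1+\xi)^{2N-2}\prod_{j=1}^{N-1}(\xi-\xi_j)^2,\qquad I_j=\{\xi\geq0:|\xi-\xi_j|\leq\tfrac14\}.
\]

\begin{proposition}\label{prop:conc}
We have $\int r_N\,d\sigma=O(n^{-N})$ and $\sigma(I_N)=O(n^{-N})$.
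\end{proposition}

\begin{proof}
The second bound follows from the first, since $r_N$ is bounded below on $I_N$ by a positive constant. We argue by induction, so we may assume that $\sigma(I_j)=O(n^{-j})$ for $0\leq j<N$.

By Lemma~\ref{lem:T}(b), the space $T_\infty W_N$ consists of the polynomials
\[
\xi\prod_{j=1}^{N-1}(\xi^2-j^2)\cdot u(\xi^2),\qquad\deg u\leq N-1.
\]
The coefficient of $\xi^{4N-3}$ and the derivatives at $1,\ldots,N-1$ are coordinates on this space. Since $T\to T_\infty$ and $\xi_j\to j$, for large $n$ there is a unique $P\in W_N$ such that $Q=TP$ is monic of degree $4N-3$ and
\[
Q'(\xi_j)=0,\qquad1\leq j<N.
\]
Moreover $P$ is bounded, and the coefficients of $Q$ converge to those of $\xi\prod_{j=1}^{N-1}(\xi^2-j^2)^2$. As $P(1)=0$, parts (c) and (d) of Lemma~\ref{lem:T} give
\[
Q(\xi_j)=O(n^{j-N}),\qquad0\leq j<N.
\]

For $1\leq j<N$, the polynomial $(Q(\xi)-Q(\xi_j))/(\xi-\xi_j)^2$ converges to a polynomial that is positive on $[j-\frac13,j+\frac13]$. Likewise $(Q(\xi)-Q(0))/\xi$ converges to one that is positive on $[0,\frac13]$. On the complement of $I_0\cup\cdots\cup I_{N-1}$ in $[0,\infty)$, convergence of the coefficients shows that $Q(\xi)/(1+\xi)^{4N-3}$ is bounded below by a positive constant. Hence there are constants $c,C>0$ with
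\[
Q\geq c\,r_N-C\sum_{j=0}^{N-1}n^{j-N}\mathbf 1_{I_j}\quad\text{on }[0,\infty).
\]
Since $P^\vee=P$, the relation \eqref{eq:sumrule} reads $\int Q\,d\sigma=0$. We conclude that
\[
c\int r_N\,d\sigma\leq C\sum_{j=0}^{N-1}n^{j-N}\sigma(I_j)=O(n^{-N}).\qedhere
\]
\end{proof}

\begin{remark}
The numbers $n\xi_j=j(n-j)$ are the exceptional eigenvalues of $\Delta$ expected on congruence quotients; compare \cite{BLS}. Proposition~\ref{prop:conc} singles them out with no arithmetic hypothesis.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:wick}}\label{ss:wick}
Take $N=2A+2$ and $\varepsilon=n^{-N/2}$. The interval $[0,\varepsilon]$ for $\Delta/n$ is the interval $[0,n^{-A}]$ for $\Delta$, so
\[
\mu([0,\varepsilon])=\|e_0\|^2,\qquad\nu([0,\varepsilon])=\|S_0\|^2.
\]

Let $Q$ be a bounded polynomial of degree at most $4N-3$ with $Q(\xi_j)=O(n^{j-N})$ for $1\leq j<N$. We claim that
\begin{equation}\label{eq:tail}
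\int_{(\varepsilon,\infty)}|Q|\,d\sigma=O(\varepsilon).
\end{equation}
Indeed, on $I_j$ with $1\leq j<N$ we have
\[
|Q|=O(n^{j-N}+|\xi-\xi_j|)=O(n^{j-N}+\varepsilon+r_N/\varepsilon).
\]
On the rest of $(\varepsilon,\infty)$ we have $|Q|=O(r_N/\varepsilon)$. Now \eqref{eq:tail} follows from Proposition~\ref{prop:conc}.

Let $\chi$ be the polynomial of degree less than $2N$ with $\chi\equiv1$ modulo $x^N$ and $\chi\equiv0$ modulo $(1-x)^N$. Put $P=\chi\psi_1$. Then $P$ is bounded, both $P-\psi_1$ and $P^\vee$ are divisible by $x^N$, and $P^\vee(1)=-1/n$. By Lemma~\ref{lem:T}, the numbers $\beta(P)$ and $\beta(P^\vee)$ are $O(n^{-N})$, and for $1\leq j<N$,
\begin{align*}
TP(0)&=O(n^{-N}),&TP(\xi_j)&=1+O(n^{j-N}),\\
T(P^\vee)(0)&=-\tfrac1n+O(n^{-N}),&T(P^\vee)(\xi_j)&=O(n^{j-N}).
\end{align*}
The polynomials $TP-1$ and $T(P^\vee)$ are bounded and have degree less than $2N$, so \eqref{eq:tail} applies to them. On $[0,\varepsilon]$ they differ from their values at $0$ by $O(\varepsilon)$. The relation \eqref{eq:sumrule} for $P$ therefore gives
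\[
\mu((\varepsilon,\infty))-\tfrac1n\,\nu([0,\varepsilon])=O(\varepsilon),
\]
and the same relation for $P^\vee$ gives
\[
\nu((\varepsilon,\infty))-\tfrac1n\,\mu([0,\varepsilon])=O(\varepsilon).
\]
Since $\varepsilon=n^{-A-1}$, these imply \eqref{eq:wick1} and \eqref{eq:wick2} for large $n$.\qed

\section{Holomorphic maps to balls of smaller dimension}

We now fix $\rho:\Gamma\to G'=PU(m,1)$ and a $\rho$-equivariant holomorphic map $f:\B^n\to\B^m$. We attach to $f$ a one-form $\eta$ (\S\ref{ss:eta}) and prove a Hardy inequality for its coefficient bundle (\S\ref{ss:hardy}). When $m<n$, Theorem~\ref{thm:wick} produces an almost parallel section of that bundle, and the Hardy inequality then bounds the energy of $f$ (\S\ref{ss:energy}). Compact targets are treated in \S\ref{ss:siu}.

\subsection{The one-form attached to $f$}\label{ss:eta}
We use the standard Hilbert space embedding of the ball; compare \cite{FH}. Let $\Hs$ be the Hilbert sum of the spaces $\operatorname{Sym}^k\C^m$ for $k\geq1$, and let $H(y)=\sum_{k\geq1}y^{\otimes k}/\sqrt k$. Then $H:\B^m\to\Hs$ is holomorphic and
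\begin{equation}\label{eq:kernel}
\langle H(y),H(y')\rangle=-\log(1-\langle y,y'\rangle).
\end{equation}
An element of $G'$ changes this kernel by the sum of a function of $y$ and a function of $y'$. The differences $H(y)-H(y')$ span a dense subspace of $\Hs$. Hence there is a unitary representation $\pi$ of $G'$ with
\[
\pi(g)\big(H(y)-H(y')\big)=H(gy)-H(gy').
\]

Let $\Gamma$ act on $\Hs$ through $\pi\circ\rho$, and put $\eta=d(H\circ f)$. By \eqref{eq:kernel}, the function $e$ in \eqref{eq:eS} equals $|df|^2$. At each point, $S$ is a positive operator of trace $e$ and rank at most $m$. Therefore
\begin{equation}\label{eq:rank}
e^2/m\leq|S|^2\leq e^2.
\end{equation}

\subsection{A Hardy inequality}\label{ss:hardy}

\begin{lemma}\label{lem:hardy}
Let $s$ be a section of Sobolev class $H^1$ of the flat bundle on $X$ with fiber $\Hs\otimes\overline\Hs$. Then
\[
\int_Xe\,|s|^2\leq16m^2\int_X|ds|^2.
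\]
\end{lemma}

\begin{proof}
First let $\tau$ be a smooth section of the flat bundle with fiber $L^2(G',\ell^2)$, where $G'$ acts by left translation. The Busemann function
\[
b(y)=\log\frac{1-|y|^2}{|1-y_1|^2}
\]
satisfies $i\partial\overline\partial b=-\kappa$ and $|db|=1$. For $g\in G'$ put $u_g(z)=b(g^{-1}f(z))$. Since $f$ is holomorphic, $\Delta u_g=e$ and $|du_g|^2\leq e$. The derivatives of $u_g$ of positive order are locally bounded, uniformly in $g$, and $u_{\rho(\gamma)g}(\gamma z)=u_g(z)$. So $\int_{G'}|\tau(z,g)|^2\,du_g\,dg$ is a smooth one-form on $X$. Integrating its divergence and applying the Cauchy--Schwarz inequality gives
\[
\int_Xe\,|\tau|^2\leq2\Big(\int_Xe\,|\tau|^2\Big)^{1/2}\Big(\int_X|d\tau|^2\Big)^{1/2},
\]
that is,
\begin{equation}\label{eq:hardyreg}
\int_Xe\,|\tau|^2\leq4\int_X|d\tau|^2.
\end{equation}

For fixed $y,y'\in\B^m$, the Euclidean distance between $gy$ and $gy'$ is at most a constant times $(1-|g0|^2)^{1/2}$. By \eqref{eq:kernel}, the matrix coefficients of $\pi$ on the span of the vectors $H(y)-H(y')$ satisfy a bound of the same form. The invariant measure on $\B^m$ has density $(1-|y|^2)^{-m-1}$. It follows that $(\pi\otimes\overline\pi)^{\otimes m}$ has square-integrable matrix coefficients on a dense subspace. Any such representation embeds in a multiple of the regular representation \cite[Ch.~V, \S1.2]{HT}.

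By density we may assume that $s$ is smooth. For $\delta>0$ we can then apply \eqref{eq:hardyreg} to $\tau=(|s|^2+\delta)^{(1-m)/2}s^{\otimes m}$. We have $|d\tau|\leq(2m-1)|ds|$, and $|\tau|\to|s|$ as $\delta\to0$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:energy}}\label{ss:energy}
Assume $m<n$, and apply Theorem~\ref{thm:wick} with an integer exponent $A'\geq A+5$. By \eqref{eq:wick2}, \eqref{eq:rank} and the inequality $\|e_0\|\leq\|e\|$,
\begin{equation}\label{eq:lower}
\|S_0\|^2\geq\Big(\frac1{n-1}-\frac1n-n^{-A'}\Big)\|e\|^2\geq\frac{\|e\|^2}{n^2}\geq\frac1{n^2}\Big(\int_Xe\Big)^2.
\end{equation}
On the other hand, $\int_X|dS_0|^2\leq n^{-A'}\|S_0\|^2$. Since $S_0$ is an orthogonal projection of $S$, Lemma~\ref{lem:hardy} gives
\[
\|S_0\|^4=\Big(\int_X\langle S_0,S\rangle\Big)^2\leq\Big(\int_Xe\,|S_0|\Big)^2\leq\int_Xe\cdot\int_Xe\,|S_0|^2\leq16m^2n^{-A'}\|S_0\|^2\int_Xe.
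\]
Combining this with \eqref{eq:lower}, we obtain $\int_Xe\leq16n^{4-A'}$. This is at most $n^{-A}$ when $n\geq16$.\qed

\subsection{Compact targets}\label{ss:siu}

\begin{proof}[Proof of Theorem~\ref{thm:siu}]
Let $f:X'\to Y$ be a non-constant holomorphic map to a compact ball quotient of dimension $m<n$. The canonical bundle $K_Y$ is ample, with curvature form $(m+1)\kappa$. By Angehrn and Siu \cite{AS}, the bundle $K_Y\otimes M^l$ is globally generated whenever $M$ is ample and $l\geq(m^2+m+2)/2$. Hence $K_Y^r$ is globally generated for $r=(m^2+m+4)/2\leq n^2$.

Let $L$ be the norm from $X'$ to $X$ of the line bundle $f^*K_Y^r$. Given a point of $X$, some section of $f^*K_Y^r$ has no zero on the fiber above it, and the norm of this section does not vanish at that point. Thus $L$ is globally generated. In the notation of Appendix~\ref{appendix},
\[
\deg L=d\,r(m+1)\int_{X'}|df|^2>0.
\]
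Apply Theorem~\ref{thm:energy} with exponent $A+4$ to a lift of $f$. Together with Lemma~\ref{lem:BLY}, it gives $\lambda_1(X)\leq2d\,n^3n^{-A-4}\leq d\,n^{-A}$ for large $n$. This proves (a).

For (b), apply (a) with exponent $A+1$. A non-constant map would give $\lambda_1(X)\leq1/n$, which contradicts \eqref{eq:gap} for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The homomorphism is induced by a harmonic map $X\to Y$ between the corresponding ball quotients. By the theorems of Siu and of Carlson and Toledo \cite[\S7]{CT}, there are three possibilities: the image of this map lies in a closed geodesic; the map is holomorphic or antiholomorphic; or it factors through a holomorphic map from $X$ onto a compact Riemann surface. In the first case the image of $\Gamma$ is cyclic. In the second case the map is constant, by Theorem~\ref{thm:siu}(b) applied to $Y$ or to its complex conjugate. In the third case the Riemann surface has genus at most one, again by Theorem~\ref{thm:siu}(b). The image of $\Gamma$ is then an abelian subgroup of $\pi_1(Y)$, and hence is cyclic.
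\end{proof}

\appendix
\section{The first eigenvalue}\label{appendix}

We collect here the two known bounds for $\lambda_1$ that were used in \S\ref{ss:siu}.

\subsection{An upper bound}
Let $L$ be a holomorphic line bundle on a compact ball quotient $X$. Choose a hermitian metric on $L$ and let $\theta=-i\partial\overline\partial\log|s|^2$ be its curvature form, where $s$ is a local holomorphic frame. The number $\deg L=\int_X\tr_\kappa\theta$ does not depend on the metric. The next lemma is the inequality of Bourguignon, Li and Yau \cite{BLY}. We include the proof because our map need not be an immersion.

\begin{lemma}\label{lem:BLY}
If $L$ is globally generated and $\deg L>0$, then $\lambda_1(X)\leq2\deg L$.
\end{lemma}

\begin{proof}
A basis $z=(z_0,\ldots,z_q)$ of $H^0(X,L)$ defines a map $X\to\mathbb P^q$, with $q\geq1$, whose image lies in no hyperplane. The integral $\int_X\log(|\ell(z)|^2/|z|^2)$ is bounded below as $\ell$ ranges over linear forms of norm one. Hence the function $g\mapsto\int_X\log(|gz|^2/|z|^2)$ on $SL_{q+1}(\C)$ tends to $+\infty$ with $\|g\|$, and has a minimum. After a change of basis, the minimum is at the identity. The projector $p=zz^*/|z|^2$ then has mean $I/(q+1)$. A direct computation gives $|dp|^2=\tr_\kappa(i\partial\overline\partial\log|z|^2)$. Therefore
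\[
\frac q{q+1}\,\lambda_1(X)=\lambda_1(X)\int_X\Big|p-\frac I{q+1}\Big|^2\leq\int_X|dp|^2=\deg L.\qedhere
\]
\end{proof}

\subsection{Congruence quotients}
There is an absolute constant $c>0$ such that
\begin{equation}\label{eq:gap}
\lambda_1(X)\geq c
\end{equation}
for every compact congruence arithmetic ball quotient $X$ of dimension $n\geq2$. This is a weak form of the bounds of Burger and Sarnak \cite{BS}, Clozel \cite{Clozel}, and Bergeron and Clozel \cite{BC1,BC2}. It is the only place where arithmetic enters the paper, and a lower bound by any fixed negative power of $n$ would serve equally well.

\end{document}
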